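\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{natbib}
\usepackage{setspace}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Using Random Tilts to Learn \\ Functions of Many Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A binary outcome that is an arbitrary function of $k$ halfspaces in $\mathbb R^n$ can be learned from random examples in subexponential time, even when $k$ grows like a power of $n$. We show that, for every fixed $\gamma>0$, time $\exp\{k^{2+\gamma}\sqrt n\,(\log kn)^{O(1)}\}$ suffices under every distribution of the covariates. No margin condition and no bound on the precision of the data or the coefficients are needed. The bound of Alman, Patel and Servedio is $\exp\{\sqrt n\,(\log n)^{O(k)}\}$, which is subexponential only for $k=O(\log n/\log\log n)$. Ours is subexponential for all $k\le n^{1/4-\gamma}$. The algorithm uses unlabeled data to list regions, one of which is large and nearly contained in a single cell of the unknown arrangement of hyperplanes.
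\end{abstract}

\onehalfspacing

\section{Introduction}

Linear threshold rules are the basic building blocks of classification. A single halfspace can be learned in polynomial time under any distribution by linear programming; see \cite{behw}. Much less is known when the outcome depends on several halfspaces, as it does in a network of threshold units. Most positive results restrict the distribution, the margin or the size of the weights; see, e.g., \cite{kos}. The usual route to distribution-free results, which is to represent the outcome by a low-degree polynomial threshold, fails already for the intersection of two halfspaces \citep{sherstov}. Recently, \cite{aps} gave the first subexponential algorithm without such restrictions. It learns any function of $k$ halfspaces in $\mathbb R^n$ in time $\exp\{\sqrt n(\log n)^{O(k)}\}$. The exponent is itself exponential in $k$, so their result leaves open whether even $\log n$ halfspaces can be learned in time $2^{o(n)}$.

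This paper answers that question. We replace the factor $(\log n)^{O(k)}$ by $k^{2+\gamma}$ times a power of $\log kn$ that depends only on $\gamma$. The running time is thus $\exp\{\sqrt n(\log n)^{O(1)}\}$ for any polylogarithmic number of halfspaces, and it stays subexponential until $k$ is nearly $n^{1/4}$. The covariates, the coefficients and the function that combines the halfspaces are all arbitrary.

The result follows from a geometric statement that involves no labels. Given any finite set of points, we construct a list of simply described regions. One of them contains a fraction at least $\exp\{-k^{2+\gamma}\sqrt n(\log kn)^{O(1)}\}$ of the points, and almost all of these lie on the same side of each of the $k$ unknown hyperplanes. Such a region gives a weak predictor, which can then be boosted. We take this plan from \cite{aps}, along with two of its tools: the Forster transform, and the use of a Gaussian vector that happens to be correlated with an unknown normal vector.

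The difficulty is that a restriction that fixes the sign of one halfspace may undo the work done on the others. We deal with this in three steps. First, we treat all halfspaces by one exponential tilt, after which each linear index either has a fixed sign or has become small. Second, we show that a set on which an index has become very small either can be removed or reveals information about that index. A log-determinant identity limits the number of times this can happen. Third, we look for such sets in advance, on several time scales, so that long searches are paid for by many halfspaces at once. The choice of the tilt is a variant of the sign-maximization argument of \cite{bang}, and its implementation uses the Gaussian identity behind the stochastic localization of \cite{eldan}. The nesting of time scales resembles the logarithmic method of \cite{bentley-saxe}.

Section 2 sets out the model and the Forster transform. Section 3 builds the algorithm and states its guarantees. Section 4 compares it with existing methods, and Section 5 concludes. All proofs are collected in the Appendix.

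Some notation is used throughout. Sets of sample points are multisets, $|S|$ is the number of points in $S$, and $\mathbb E_S$ is the average over $S$. We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the Euclidean and maximum norms, a prime for transposition, and $A\preceq B$ when $B-A$ is positive semidefinite. The letter $C$ and the symbol $O(\cdot)$ denote absolute constants unless a dependence is indicated.

\section{Preliminaries}

\subsection{Functions of Halfspaces}

Let $Z$ have an arbitrary distribution on $\mathbb R^n$, put $X=(1,Z')'$ and $d=n+1$, and let
\begin{equation}\label{model}
Y=g\big(\sgn(w_1'X),\ldots,\sgn(w_k'X)\big),
\end{equation}
where $\sgn(0)=1$, and where $w_1,\ldots,w_k\in\mathbb R^d$ and $g:\{-1,1\}^k\to\{-1,1\}$ are unknown. A \emph{PAC learner} receives $k$, $\varepsilon$, $\delta$ and independent copies of $(Y,X)$. With probability at least $1-\delta$, it must return a classifier whose error probability is at most $\varepsilon$. The classifier need not have the form \eqref{model}. We count arithmetic operations, square roots, comparisons and draws of Gaussian or uniform variables at unit cost.

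On a finite sample we may assume that $w_i'x\ne0$ for all $i$ and all sample points $x$, since a small increase in the intercepts changes no signs. We call $(\sgn(w_i'x))_{i\le k}$ the \emph{pattern} of $x$.

\subsection{Forster Transform}

The following is Proposition 7.1 of \cite{dtk}, with their accuracy parameter set to $1/2$.

\begin{lemma}\label{forster}
There is a randomized algorithm that, given a finite set $S$ of nonzero vectors in $\mathbb R^d$, runs in time $\poly(|S|,d)$ and with high probability returns a subspace $V\neq\{0\}$ and a linear map $T:V\to\mathbb R^{\dim V}$ such that (a) $|S\cap V|\ge|S|\dim V/d$, and (b) with $y=Tx/\|Tx\|$, all eigenvalues of $\mathbb E_{S\cap V}\,yy'$ lie between $1/(2\dim V)$ and $3/(2\dim V)$.
\end{lemma}

\noindent
Both properties can be checked, so repetition makes the failure probability as small as we need. By (b), $T$ is invertible. We pad $Tx$ with zeros and regard it as a vector in $\mathbb R^d$.

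\section{Learning by Random Tilts}

\subsection{Framework}

Fix an integer $J\ge1$, the number of time scales. Let $N=\max\{k,d,2^{J^2},N_0\}$ for a large absolute constant $N_0$, and let $\ell=\lceil\log_2N\rceil$. Define
\[
\tau=20\ell,\qquad \Gamma=10\tau k\sqrt d,\qquad b=9\Gamma,\qquad D=\lceil(4k)^{1/J}\rceil .
\]
Let $\Delta_0$ and $L$ be the least powers of two with $\Delta_0\ge16\ell^2$ and $L\ge2JD\Delta_0$. Let $\mathcal D$ be the set of powers of two in $[\Delta_0,L]$. Finally, put
\[
\Lambda=32J\ell,\quad \Pi=49\Lambda\ell^2,\quad c_j=64LDb\,(12\Pi D)^j,\quad \nu_{j,\Delta}=\frac{D^jL}{\Lambda\Delta},\quad K=2c_J .
\]
Since $D^J\le2^J\cdot4k$ and $J^2\le\ell$, we have
\begin{equation}\label{sizes}
K\le k^{2+2/J}\sqrt d\,(C\ell)^{4J+4}\le N^6,\qquad L\le N^2,\qquad|\mathcal D|\le2\ell .
\end{equation}
The input is a set $S_0$ of $m$ points, where $\ln m\le N^{10}$.

The algorithm keeps a current set $S\subseteq S_0$, which only shrinks, and a coordinate system for each halfspace under consideration. A \emph{chart} for halfspace $i$ consists of a map $T$ from Lemma \ref{forster} whose domain contains $S$, a \emph{scale} $\sigma\in\{1,2^{-1},\ldots,2^{-L}\}$, and a positive definite $d\times d$ matrix $M$. Let $a$ be the unit vector in the range of $T$ for which $x\mapsto a'Tx$ is a positive multiple of $x\mapsto w_i'x$ on the domain of $T$. Put
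\[
u(x)=\frac{Tx}{\sqrt d\,\|Tx\|_\infty},\qquad t(x)=a'u(x).
\]
Thus $d^{-1/2}\le\|u(x)\|\le1$, and $t(x)$ has the sign of $w_i'x$. The algorithm knows $u$, but not $a$ or $t$.

A chart is \emph{valid} on $S$ if
\begin{equation}\label{valid}
u(x)'M^{-1}u(x)\le2d\ \text{ for all }x\in S,\qquad\text{and}\qquad a'Ma\le3\sigma^2 .
\end{equation}
By the Cauchy--Schwarz inequality, a valid chart satisfies
\begin{equation}\label{pointwise}
t(x)^2\le6d\sigma^2\quad\text{for all }x\in S .
\end{equation}
A chart is \emph{visible} at $x$ if $|t(x)|\ge\sigma/(8d)$. It is \emph{$\Delta$-thin} on a set $P$ if $t(x)^2\le6d\,4^{-\Delta}\sigma^2$ for all $x\in P$. A \emph{state} consists of $S$ and a list of \emph{active} charts, at most one for each halfspace. It is valid if all active charts are valid on $S$.

\subsection{Tilting and Zooming}

We use three operations on states.

\emph{Opening.} Apply Lemma \ref{forster} to $S$ and replace $S$ by $S\cap V$. Give the first halfspace that has no active chart the chart with this $T$, with $\sigma=1$ and with $M=I$.

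\emph{Tilting.} Let $\xi(x)$ stack the vectors $M_i^{-1/2}u_i(x)/\sqrt{2kd}$ of all active charts, so that $\|\xi(x)\|\le1$. (Cholesky factors serve equally well as square roots.) Draw $\theta\sim\mathbb N(0,\Gamma I)$ and, independently, $h$ uniform on $[-3\Gamma,3\Gamma]$. Replace $S$ by
\[
S(\theta,h)=\big\{x\in S:\ \theta'\xi(x)-\Gamma\|\xi(x)\|^2/2\ge h\big\}.
\]

\emph{Zooming.} For one active chart, replace $\sigma$ by $\sigma/2$. With this new scale, replace $M$ by $\mathbb E_S\,uu'+\sigma^2I$, and delete from $S$ the points with $u'M^{-1}u>2d$. After its $L$-th zoom a chart is \emph{retired} and ceases to be active.

\begin{lemma}\label{tilt}
For every valid state there are $s_i\in\{-1,0,1\}$, one for each active chart, such that the following holds with probability at least $e^{-7\Gamma}$. The set $S(\theta,h)$ has at least $e^{-4\Gamma}|S|$ points, and all but a fraction $N^{-3}$ of them satisfy, for every active chart,
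\begin{equation}\label{dichotomy}
s_it_i(x)>\sigma_i/8\ \text{ if }s_i\ne0,\qquad |t_i(x)|\le\sigma_i/2\ \text{ if }s_i=0 .
\end{equation}
\end{lemma}

\noindent
We call such a tilt \emph{successful}, and we call a chart \emph{undecided} if $s_i=0$.

\begin{lemma}\label{zoom}
Suppose that a successful tilt has just been applied to a valid state.
(a) Zooming an undecided chart keeps at least half of the points and leaves all charts valid.
(b) If no chart is undecided, opening keeps at least a fraction $1/d$ of the points and gives a valid state. All active charts, including the new one, are then simultaneously visible at a fraction at least $1/(8d)$ of the points.
Part (b) also applies to the initial state, which has no charts.
\end{lemma}

These lemmas suggest that we tilt and zoom until no chart is undecided, open one more chart, and repeat. If no chart were ever retired, this would end after $k$ openings. But a tilt may select a rare subpopulation that lies extremely close to some of the hyperplanes, and this may happen again and again. The next subsection provides the means to prevent it.

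\subsection{Learning from Thin Sets}

For a chart and a number $\Delta\in\mathcal D$, a \emph{record} is a triple $(Q,B,\rho)$. The matrix $Q$ bounds the data, in the sense that $u(x)u(x)'\preceq Q$ on $S$. The positive definite matrix $B$ bounds the unknown vector, in the sense that $a'Ba$ is small. A record is created with the values
\[
Q=2dM,\qquad B=M/(3\sigma^2),\qquad\rho^2=6d\,4^{-\Delta}\sigma^2 ,
\]
and its \emph{potential} is
\[
\Phi=\ln\det(B+Q/\rho^2)-\ln\det B .
\]
Given a nonempty set $P\subseteq S$, let $\Sigma=\mathbb E_P\,uu'$ and $\rho_+^2=4kd\rho^2$. There are two ways to update the record.
\begin{itemize}
\item The \emph{data update} replaces it by $(2kd\,\Sigma,B,\rho_+)$. It is used only together with a restriction of $S$ to points at which $uu'\preceq2kd\,\Sigma$.
\item The \emph{coefficient update} replaces it by $(Q,B+\Sigma/(2\rho^2),\rho_+)$.
\end{itemize}

\begin{lemma}\label{records}
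(a) The potentials after the two updates sum to at most $\Phi$.

(b) Let a record be created for a valid chart, which is then zoomed at most $\Delta/2$ times. Suppose that every update at least halves the potential, that every coefficient update uses a set on which the chart is $\Delta$-thin, and that after every update the chart is visible at some point of $S$. Then the record is updated fewer than $4\ell$ times.
\end{lemma}

\noindent
Whether the data update halves the potential can be checked without knowing $a$. We can therefore split off all sets for which it does. By (a), every thin set that remains makes progress through the coefficient update.

\subsection{The Search}

We describe a procedure that makes \emph{moves}, each of which offers finitely many options and has a stated \emph{cost}. A \emph{run} is a sequence of chosen options, and its cost is the sum of the costs of its moves. The algorithm tries all runs up to a given cost. Options that leave $S$ empty are discarded.

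A \emph{basic step} has cost $b$. We draw $\lceil e^{8\Gamma}\rceil$ independent pairs $(\theta,h)$, choose one, and tilt. We then either choose an active chart and zoom it, or choose not to zoom. In the latter case, if all $k$ halfspaces have active charts, the run stops and \emph{outputs} $S$; otherwise we open a chart. Random draws are made when a state is first met, and are stored and reused whenever the same state is met again.

Blocks are defined recursively. A \emph{block of level $0$}, or \emph{round}, consists of basic steps up to and including the next opening. A \emph{block of level $j+1$} repeats the following $D$ times: make screening steps of level $j$, defined below, until one of them is closing, and then run a block of level $j$.

The \emph{first round} of a chart is the round that follows its opening. Inside a block of level $j+1$, an active chart is \emph{young} at level $j$ if its first round belongs to that block. The block keeps its own record for each young chart and each $\Delta\in\mathcal D$. Before each series of screening steps, it creates the missing records, and it recreates any record whose chart has been zoomed more than $\Delta/2$ times since that record was created.

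Fix the active charts. For $U\subseteq S$, consider all complete runs of a block of level $j$ that start from $U$, cost at most $c_j$, and end with at least $e^{-c_j}|U|$ points. Let $\mathcal H_j(U)$ be the collection of their final sets, with $\mathcal H_j(\emptyset)=\emptyset$. These runs use screening only at levels below $j$, so the definition is not circular. Call a set $P$ \emph{flat} if, for some $\Delta$, the data update based on $P$ at least halves the potential of the $\Delta$-records of at least $\nu_{j,\Delta}/2$ young charts.

A \emph{screening step of level $j$} has cost $3c_j$. It first partitions $S$, starting with $U=S$. While $\mathcal H_j(U)$ contains a flat set, take the first one, $P$, in a fixed order, with the corresponding $\Delta$ and set of charts $F$. Remove from $U$ the part
\begin{equation}\label{part}
\big\{x\in U:\ u_i(x)u_i(x)'\preceq2kd\;\mathbb E_P\,u_iu_i'\ \text{ for all }i\in F\big\}.
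\end{equation}
When no flat set remains, the options are as follows.
\begin{enumerate}
\item Replace $S$ by one of the removed parts, and make the data updates associated with it.
\item Replace $S$ by $U$, choose $P\in\mathcal H_j(U)$, $\Delta\in\mathcal D$ and a set of young charts, and make coefficient updates to their $\Delta$-records.
\item Replace $S$ by $U$ and make no update. This option is \emph{closing}.
\end{enumerate}

The algorithm opens one chart on $S_0$ and enumerates all runs of a block of level $J$, truncated at cost $c_J$. Every output is the part of $S_0$ that lies in a \emph{region} of $\mathbb R^d$, namely the set of points that pass all the restrictions made along its run. The algorithm returns the list of these regions.

\subsection{Main Results}

\begin{theorem}\label{regions}
Let $S_0$ consist of $m$ points with $\ln m\le N^{10}$, and let $w_1,\ldots,w_k$ be nonzero on all of them. The algorithm runs in time $e^{O(K)}\poly(m)$, and its regions belong to a fixed class of VC dimension $e^{O(K)}$. With probability at least $0.99$, one of them contains at least $e^{-K}m$ points of $S_0$, all but a fraction $N^{-3}$ of which have the same pattern.
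\end{theorem}

\begin{theorem}\label{main}
For every integer $J\ge1$, there is a PAC learner for \eqref{model} that works under every distribution of $Z$ and runs in time
\[
\exp\Big\{k^{2+2/J}\sqrt n\,(C\ell)^{4J+4}\Big\}\cdot\poly\big(1/\varepsilon,\log(1/\delta)\big),
\qquad \ell=O(J^2+\log kn).
\]
\end{theorem}

\begin{corollary}\label{range}
Fix $\varepsilon$ and $\delta$. Functions of $k$ halfspaces in $\mathbb R^n$ are PAC learnable under every distribution
(a) in time $\exp\{\sqrt n(\log n)^{O(1)}\}$ if $k=(\log n)^{O(1)}$, and
(b) in time $\exp\{k^2n^{1/2+o(1)}\}$ if $k\le n$.
In particular, the time is $\exp\{n^{1-2\gamma+o(1)}\}$ if $k\le n^{1/4-\gamma}$.
\end{corollary}

\noindent
The corollary covers intersections, unions, majorities and parities of $k$ halfspaces. It also covers layered threshold networks of any depth and size whose first layer has $k$ units.

\section{Comparison with Existing Methods}

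\subsection{Dependence on the Number of Halfspaces}

\cite{aps} fix the halfspaces one at a time. To survive later restrictions, an earlier halfspace must be fixed more strongly, by a logarithmic factor. These factors compound, and this is the source of $(\log n)^{O(k)}$. In Lemma \ref{tilt}, all halfspaces enter with the same strength, and a tilt costs $O(k\sqrt d\,\ell)$. Screening then limits the total cost to that of about $k^{1+2/J}$ tilts. The product of the two gives our exponent.

\subsection{Results under Additional Structure}

Other recent results use structure that we do not assume. \cite{patel-vempala} learn intersections of many halfspaces in a time that depends on a margin. \cite{lu} obtains a tradeoff between time and sample size for the intersection of two halfspaces on rational inputs. On the Boolean cube, \cite{esfandiari-hajiaghayi} learn functions of $n^{1-\beta}$ halfspaces in time $2^{O(n/\log\log n)}$, even with arbitrary labels. Their result allows more halfspaces than ours, and it allows noise. For noiseless labels and $k\le n^{1/4-\gamma}$, Corollary \ref{range} saves a power of $n$ in the exponent and applies to arbitrary real covariates.

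\section{Conclusion}

We have shown that any function of $k$ halfspaces can be learned under any distribution with an exponent that is nearly quadratic in $k$ and of order $\sqrt n$ in the dimension. The range of subexponential learnability thereby grows from fewer than $\log n$ halfspaces to nearly $n^{1/4}$. We do not claim that the power of $k$ is optimal. Reducing it by the present approach would require tilts that act on only a few halfspaces at a time. Our learning guarantee is for noiseless labels.

\clearpage
\section*{Appendix}
\appendix

\section{Proof of Lemma \ref{tilt}}

\paragraph{Choice of signs.}
Let $\phi_i=4\tau t_i/\sigma_i$. For a vector $s$ with entries in $\{-1,0,1\}$, let $W(s)=\mathbb E_S\exp(\sum_is_i\phi_i)$. Choose $s$ to maximize $\ln W(s)-\tau\sum_i|s_i|$, and write $W=W(s)$. Comparison with $s=0$ gives $W\ge1$. Let $\pi$ be the distribution on $S$ with weights proportional to $\exp(\sum_is_i\phi_i)$.

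If $s_i\ne0$, changing $s_i$ to $0$ shows that $\mathbb E_\pi e^{-s_i\phi_i}\le e^{-\tau}$. Hence $\pi\{s_i\phi_i\le\tau/2\}\le e^{-\tau/2}$. If $s_i=0$, changing it to $\pm1$ shows that $\mathbb E_\pi e^{\pm\phi_i}\le e^\tau$. Hence $\pi\{|\phi_i|>2\tau\}\le2e^{-\tau}$. The points that violate \eqref{dichotomy} for some chart therefore have $\pi$-probability at most $2ke^{-\tau/2}\le N^{-3}/10$.

We can write $\sum_is_i\phi_i=v'\xi$, where $v$ stacks the vectors $4\tau s_i\sqrt{2kd}\,M_i^{1/2}a_i/\sigma_i$. By \eqref{valid}, $\|v\|\le4\tau\sqrt{2kd}\sqrt{3k}\le\Gamma$.

\paragraph{An auxiliary distribution.}
Write $H_\theta(x)=\theta'\xi(x)-\Gamma\|\xi(x)\|^2/2$. Draw $x\sim\pi$, a standard Gaussian vector $\zeta$ and a standard exponential variable $E$, independently. Set
\[
\theta=v+\Gamma\xi(x)+\sqrt\Gamma\,\zeta,\qquad h=H_\theta(x)-E .
\]
Let $\psi$ be the density of $\mathbb N(0,\Gamma I)$. The joint density of $(x,\theta,h)$ is
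\begin{align*}
&\frac{e^{v'\xi(x)}}{|S|\,W}\cdot\psi(\theta-v)\,e^{(\theta-v)'\xi(x)-\Gamma\|\xi(x)\|^2/2}\cdot e^{h-H_\theta(x)}1\{h\le H_\theta(x)\}\\
&\qquad=\frac{\psi(\theta-v)\,e^h}{|S|\,W}\,1\{x\in S(\theta,h)\}.
\end{align*}
Given $(\theta,h)$, the point $x$ is thus uniform on $S(\theta,h)$. With $\mu=|S(\theta,h)|/|S|$, the density of $(\theta,h)$ is $\psi(\theta-v)e^h\mu/W$.

Each of the following events has auxiliary probability at most $1/10$.
\begin{itemize}
\item More than a fraction $N^{-3}$ of $S(\theta,h)$ violates \eqref{dichotomy}. This follows from Markov's inequality, since $x\sim\pi$.
\item $|h|>3\Gamma$. Here we use $|h|\le3\Gamma/2+\sqrt\Gamma|\zeta'\xi(x)|+E$ and $\Gamma\ge200$.
\item $\theta'v>3\Gamma^2$. Here we use $\theta'v\le2\Gamma^2+\sqrt\Gamma\,\zeta'v$.
\item $|h|\le3\Gamma$ and $\mu<e^{-4\Gamma}$. Integrating the density bounds this probability by $e^{3\Gamma}e^{-4\Gamma}$.
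\end{itemize}
Let $\mathcal E$ be the set of $(\theta,h)$ for which none of them occurs. Every pair in $\mathcal E$ gives a successful tilt, and $\mathcal E$ has auxiliary probability at least $0.6$.

\paragraph{Change of measure.}
On $\mathcal E$ we have $\psi(\theta-v)\le\psi(\theta)e^{\theta'v/\Gamma}\le\psi(\theta)e^{3\Gamma}$, so the auxiliary density is at most $e^{6\Gamma}\psi(\theta)$. The density used by the algorithm is $\psi(\theta)/(6\Gamma)$. The algorithm therefore draws a pair in $\mathcal E$ with probability at least $0.6e^{-6\Gamma}/(6\Gamma)\ge e^{-7\Gamma}$. \qed

\section{Proofs of Lemmas \ref{zoom} and \ref{records}}

\begin{proof}[Proof of Lemma \ref{zoom}]
Validity is preserved when $S$ shrinks, so only the zoomed or opened chart needs attention.

For (a), let $\sigma$ be the old scale and $\Sigma=\mathbb E_Suu'$. By \eqref{pointwise} and \eqref{dichotomy},
\[
a'\Sigma a\le\sigma^2/4+6d\sigma^2N^{-3}\le\sigma^2/2 .
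\]
The new matrix $M=\Sigma+(\sigma/2)^2I$ thus satisfies $a'Ma\le3(\sigma/2)^2$. Also $\mathbb E_S\,u'M^{-1}u=\tr(M^{-1}\Sigma)\le d$, so at most half of the points are deleted.

For (b), the size bound is Lemma \ref{forster}(a). The new chart is valid because $\|u\|\le1$ and $\|a\|=1$. Since $\mathbb E_{S\cap V}(a'y)^2\ge1/(2d)$ and $(a'y)^2\le1$, a fraction at least $1/(4d)$ of $S\cap V$ has $(a'y)^2\ge1/(4d)$. At these points $|t|\ge|a'y|/\sqrt d\ge1/(2d)$, so the new chart is visible. The old charts are visible wherever \eqref{dichotomy} holds, and this fails on a fraction at most $dN^{-3}\le1/(8d)$ of $S\cap V$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{records}]
Put $B_+=B+\Sigma/(2\rho^2)$. The data update gives the potential $\ln\det B_+-\ln\det B$. The coefficient update gives $\ln\det(B_++Q/\rho_+^2)-\ln\det B_+$. Since $P\subseteq S$, we have $\Sigma\preceq Q$. Since also $\rho_+^2\ge2\rho^2$, it follows that $B_++Q/\rho_+^2\preceq B+Q/\rho^2$. Adding the two potentials proves (a).

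For (b), let $\sigma_0$ be the scale at creation. Initially $a'Ba\le1$ and
\[
\Phi=d\ln(1+4^\Delta)\le2dL\le2^{4\ell}.
\]
The scale never increases and $\rho$ never decreases. A $\Delta$-thin set therefore has $a'\Sigma a\le\rho^2$, and each update adds at most $1/2$ to $a'Ba$.

Suppose that $4\ell$ updates are made. Just after the last one, $\Phi\le1$, which implies $Q\preceq2\rho^2B$. For every $x\in S$ we then have
\[
t(x)^2\le a'Qa\le2\rho^2(1+2\ell)=12d(1+2\ell)(4kd)^{4\ell}\,4^{-\Delta}\sigma_0^2 .
\]
The current scale is at least $2^{-\Delta/2}\sigma_0$, so a visible point has $t(x)^2\ge2^{-\Delta}\sigma_0^2/(64d^2)$. Together these give
\[
2^\Delta\le768d^3(1+2\ell)(4kd)^{4\ell}<2^{16\ell^2},
\]
which contradicts $\Delta\ge\Delta_0$.
\end{proof}

\section{Proof of Theorem \ref{regions}}

\paragraph{Step 1: Number of options and running time.}
We show by induction on the level that a move of cost $c$ has at most $e^c$ options. A basic step has at most $\lceil e^{8\Gamma}\rceil(k+1)\le e^b$ options. Suppose that the claim holds for the moves in a block of level $j$. If options are chosen uniformly at random, any given run of cost at most $c_j$ is followed with probability at least $e^{-c_j}$. Hence at most $e^{c_j}$ such runs are complete, and at most $e^{c_j}$ have any given number of moves. In particular, $|\mathcal H_j(U)|\le e^{c_j}$.

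Now consider a screening step of level $j$. Let $\Sigma_i=\mathbb E_Pu_iu_i'$, with pseudoinverse $\Sigma_i^+$. For $x\in P$, the condition on chart $i$ in \eqref{part} is equivalent to $u_i'\Sigma_i^+u_i\le2kd$, and $\mathbb E_P\,u_i'\Sigma_i^+u_i\le d$. By Markov's inequality and a union bound, the part \eqref{part} contains at least half of $P$, and hence at least $e^{-c_j}|U|/2$ points. Counting the remainder, the partition has at most
\begin{equation}\label{parts}
2e^{c_j}\ln m+2\le e^{2c_j}
\end{equation}
parts. The step has at most $e^{2c_j}+e^{c_j}|\mathcal D|2^k\le e^{3c_j}$ options, which completes the induction.

To enumerate the runs of level $j+1$, we process at most $(c_{j+1}+1)e^{c_{j+1}}$ moves. Each takes time $e^{O(c_j)}\poly(m)$, apart from at most $e^{2c_j}$ enumerations of lower level. Since $c_j$ grows geometrically, the total time is $e^{O(K)}\poly(m)$, and $e^{O(K)}$ states are met in all.

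\paragraph{Step 2: VC dimension.}
A restriction is made by one of four kinds of test: membership in $V$, a tilt, a zoom, or the condition in \eqref{part}. A point at which some $u_i$ is undefined is taken to fail the test. Each test has $\poly(N)$ real parameters and is evaluated with $\poly(N)$ arithmetic operations and comparisons.

A class with $p$ real parameters and a membership test of $q$ such operations has VC dimension $O(pq)$ \citep{goldberg-jerrum}. So the tests and their complements form a class of VC dimension $\poly(N)$. By \eqref{parts}, a region is an intersection of $e^{O(K)}$ members of this class. Intersections of $r$ members of a class of VC dimension $v$ have VC dimension $O(vr\log 3r)$ \citep{behw}, which gives the stated bound.

\paragraph{Step 3: A distinguished run.}
When a valid state is first met in a basic step, its pairs $(\theta,h)$ are drawn independently of the past. By Lemma \ref{tilt}, the probability that none is successful is at most $\exp(-e^\Gamma)$, and $e^\Gamma\ge N^{200}$. We repeat each call of Lemma \ref{forster} up to $N^7$ times. Since $K\le N^6$, a union bound shows that, with probability at least $0.99$, all these calls succeed and all these valid states have a successful pair. We work on this event.

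Using knowledge of $w_1,\ldots,w_k$, we single out one run. In a basic step, choose a successful tilt. Then zoom an undecided chart if there is one, and otherwise do not zoom. By Lemma \ref{zoom}, all states on this run are valid, and each basic step keeps a fraction at least $e^{-b}$ of the points.

In a screening step of level $j$, let $G$ be the set of points of $S$ at which all active charts are visible, and let $p=|G|/|S|$. Suppose for the moment that $p\ge1/(16d)$. The parts in which $G$ has share less than $(1-N^{-7})p$ contain at most $(1-N^{-7})|G|$ points of $G$ in total. By \eqref{parts}, some part has share at least $(1-N^{-7})p$ and contains at least
\[
N^{-7}e^{-2c_j}|G|\ge e^{-3c_j}|S|
\]
points. Choose such a part. If it is a removed part, take option 1.

If it is the remainder $U$, ask whether there are $P\in\mathcal H_j(U)$ and $\Delta\in\mathcal D$ such that at least $\nu_{j,\Delta}$ young charts are $\Delta$-thin on $P$. If there are, recall that $P$ is not flat. By Lemma \ref{records}(a), the coefficient update halves the potential for at least $\nu_{j,\Delta}/2$ of these charts, and we take option 2 for them. If there are not, take option 3. Thus, whenever this run starts a block of level $j<J$ from a set $S$,
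\begin{equation}\label{safe}
\begin{array}{c}
\text{for all $P\in\mathcal H_j(S)$ and $\Delta\in\mathcal D$, fewer than $\nu_{j,\Delta}$ charts}\\
\text{that are young at level $j$ are $\Delta$-thin on $P$.}
\end{array}
\end{equation}

\paragraph{Step 4: Cost of the distinguished run.}
In a block of level $j+1$, at most $D^{j+1}$ charts are ever young at level $j$. For each $\Delta$, such a chart has at most $1+2L/\Delta\le3L/\Delta$ records in succession. By Lemma \ref{records}(b), each record is updated fewer than $4\ell$ times. A screening step that is not closing makes at least $\nu_{j,\Delta}/2$ updates for some $\Delta$. The number of screening steps of level $j$ in the block is therefore at most
\begin{equation}\label{count}
D+\sum_{\Delta\in\mathcal D}\frac{12\ell D^{j+1}L/\Delta}{\nu_{j,\Delta}/2}\le D+48\ell^2\Lambda D\le\Pi D .
\end{equation}

This also justifies the supposition $p\ge1/(16d)$, by induction along the run. Screening takes place only between an opening and the next basic step. Just after the opening, $p\ge1/(8d)$ by Lemma \ref{zoom}(b). As long as the supposition has held, \eqref{count} bounds the number of screening steps since that opening by $J\Pi D\le N^6$. Each multiplies $p$ by at least $1-N^{-7}$, so the supposition continues to hold.

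By \eqref{count}, the screening steps inside a block of level $j$ cost at most
\begin{equation}\label{inner}
\sum_{i<j}D^{j-i-1}\cdot\Pi D\cdot3c_i=3\Pi c_0D^j\sum_{i<j}(12\Pi)^i\le c_j/2 .
\end{equation}
Let $R=D^J\ge4k$. The run has at most $R$ rounds, in which at most $R$ charts take part. Every basic step either zooms a chart or ends a round, so there are at most $R(L+1)\le2RL$ basic steps. The whole run costs at most $c_J/2+2RLb\le c_J$, and hence the algorithm enumerates it.

Each move of cost $c$ on this run keeps a fraction at least $e^{-c}$ of the points, and the initial opening keeps at least $1/d$. So $|S|\ge e^{-K}m$ throughout. If the run outputs, then all $k$ halfspaces have active charts and none is undecided. By \eqref{dichotomy}, all but a fraction $N^{-3}$ of $S$ then has the pattern $(s_1,\ldots,s_k)$. It remains to show that the run outputs.

\paragraph{Step 5: The run outputs.}
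Suppose that it completes all $R$ rounds without an output. Consider all pairs that consist of a block of some level $j<J$ on the run and a chart that is young at level $j$ when the block starts. Call a pair \emph{heavy} if the chart is zoomed at least $\Delta_0$ times in the block. Let $\Omega$ be the total number of these zooms over all heavy pairs.

We first bound $\Omega$ from below. Suppose that a chart with first round $r_0$ is zoomed in round $r$. Let $j\ge0$ be the least integer such that $r_0$ and $r$ lie in the same block of level $j+1$. The block of level $j$ that contains $r$ starts no earlier than $r_0$, so it forms a pair with the chart. Hence every zoom is counted in some pair.

A chart belongs to at most $D$ pairs at each level, so its pairs that are not heavy account for at most $JD\Delta_0\le L/2$ zooms. At least $R-k\ge3R/4$ charts are retired, each after $L$ zooms. Therefore
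\begin{equation}\label{lower}
\Omega\ge3RL/8 .
\end{equation}

We next bound $\Omega$ from above. Call a block of level $j$ \emph{cheap} if its cost is at most $c_j$. If a cheap block starts from $S$, its final set $P$ has at least $e^{-c_j}|S|$ points. Since random draws are reused, $P\in\mathcal H_j(S)$.

If a young chart is zoomed at least $\Delta$ times in this block, apply \eqref{pointwise} just after its last zoom in the block. It shows that the chart, with the scale that it had at the start of the block, is $\Delta$-thin on $P$. By \eqref{safe}, there are fewer than $\nu_{j,\Delta}$ such charts. Grouping the numbers of zooms into the ranges $[\Delta,2\Delta)$, we see that the block contributes at most
\[
\sum_{\Delta\in\mathcal D}2\Delta\,\nu_{j,\Delta}\le4\ell D^jL/\Lambda
\]
to $\Omega$. There are $R/D^j$ blocks of level $j$, so all cheap blocks together contribute at most $4\ell JRL/\Lambda=RL/8$.

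By \eqref{inner}, a block of level $j$ that is not cheap contains more than $c_j/(2b)$ basic steps. There are thus at most $4RLb/c_j$ such blocks. Each has at most $D^{j+1}$ young charts and contributes at most $D^{j+1}L$. Their total contribution is at most
\[
\sum_{j<J}\frac{4RLb\,D^{j+1}L}{c_j}=\frac{RL}{16}\sum_{j<J}(12\Pi)^{-j}\le\frac{RL}{8}.
\]
Hence $\Omega\le RL/4$, which contradicts \eqref{lower}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{range}}

\begin{proof}[Proof of Theorem \ref{main}]
Draw $m=\lceil e^{C_1K}\rceil$ examples, where $C_1$ is a large absolute constant. By \eqref{sizes}, $\ln m\le N^{10}$. Apply Theorem \ref{regions} to their covariates. For each listed region $\mathcal R$, form the four classifiers that are constant on $\mathcal R$ and on its complement. Among all of these, return one with the largest empirical correlation with $Y$.

With probability at least $0.99$, some listed $\mathcal R$ contains a fraction at least $e^{-K}$ of the sample, and at least $90\%$ of its sample points have the same pattern. By \eqref{model}, they have the same label $y_0$. Consider the two classifiers that equal $y_0$ on $\mathcal R$. The average of their empirical correlations is the sample mean of $y_0Y1\{X\in\mathcal R\}$, which is at least $0.8e^{-K}$.

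All candidate classifiers lie in a fixed class of VC dimension $e^{O(K)}$. If $C_1$ is large enough, then with probability at least $0.99$ their empirical and true correlations differ by at most $0.4e^{-K}$, uniformly over the class. So, under every distribution and with probability at least $0.98$, we obtain in time $e^{O(K)}$ a classifier with error at most $1/2-0.2e^{-K}$.

A learner that achieves error $1/2-\kappa$ with constant probability under every distribution can be converted into a PAC learner, in time polynomial in its running time, $1/\kappa$, $1/\varepsilon$ and $\log(1/\delta)$ \citep{schapire,freund}. The theorem follows from \eqref{sizes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
For (a), take $J=1$. For (b), take $J=\lfloor\sqrt{\log_2n}\rfloor$. Then $\ell=O(\log n)$, and both $k^{2/J}$ and $(C\ell)^{4J+4}$ are $n^{o(1)}$.
\end{proof}

\end{document}
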